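\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\pD}{{}^p\mathbf{D}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\pH}{{}^p\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
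\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}

\title{The decomposition theorem for motivic modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the decomposition theorem follows from two properties of cohomology with constant coefficients: the existence of weights, and vanishing above the dimension for affine varieties. For any cohomology theory with these properties, over an algebraically closed field of any characteristic, motivic modules carry a perverse t-structure and satisfy purity, semisimplicity and relative hard Lefschetz. For Hodge cohomology, this gives the t-structure on Drew's motivic Hodge modules without Saito's theory, answering a question of Tubach. The method also shows that a motivic t-structure forces homological and numerical equivalence to agree in positive characteristic.
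\end{abstract}

\tableofcontents

\section*{Introduction}

Let $f\colon X\to Y$ be a projective morphism of varieties, with $X$ smooth. The decomposition theorem says that the direct image of the constant sheaf is a sum of shifted simple perverse sheaves. Its proofs rest on a deep theory with coefficients: Deligne's theory of weights for $\ell$-adic sheaves \cite{WeilII} in \cite{BBD}, and polarised variations of Hodge structure in \cite{Sai} and \cite{dCM}. The recent proof in \cite{Cyc} reduces this input to Deligne's semisimplicity theorems for local systems.

Motives offer a much cheaper way to produce coefficients. Any cohomology theory of varieties gives, by extension of scalars from Voevodsky motives, categories $\D(X)$ of \emph{motivic modules} with the six operations. For Hodge cohomology these are the motivic Hodge modules of Drew \cite{Dre}. The construction provides neither a t-structure nor a decomposition theorem. So far these have been imported from an existing theory of sheaves. Ayoub \cite{Ayo1} treated Betti cohomology using constructible sheaves and Deligne's semisimplicity theorem. Tubach \cite[\S 2]{Tub} treated Hodge cohomology by embedding Drew's categories in Saito's, and asked for a construction of the t-structure that avoids this comparison.

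We prove that the whole formalism can be derived from information about constant coefficients, for every cohomology theory at once. The terms of the statement are explained in Definition~\ref{def:theory}.

\begin{thm*}[Theorems \ref{thm:perverse}, \ref{thm:decomposition} and \ref{thm:RHL}]
Consider a cohomology theory with weights over an algebraically closed field. Assume that $\HH^i(X)=0$ whenever $X$ is affine and $i>\dim X$. Then constructible motivic modules have the following properties.
\begin{enumerate}
\item They carry a self-dual perverse t-structure whose heart has finite length. Direct images by affine morphisms are right t-exact.
\item Every simple perverse object is pure, and every pure object is a direct sum of shifts of simple perverse objects. In particular the decomposition theorem holds.
\item An object has weights $\leqslant w$ if and only if all its stalks do.
\item The relative hard Lefschetz theorem holds.
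\end{enumerate}
\end{thm*}

Every Weil cohomology has a canonical extension to a theory with weights (Example~\ref{ex:weil}). The only condition is then affine vanishing for this extension. Over $\overline{\mathbb{F}}_p$ it is satisfied by every mixed Weil cohomology that has affine vanishing in the usual sense.

The mechanism is that an obstruction class becomes zero after taking tensor powers, for reasons of cohomological dimension, while weights prevent a nonzero obstruction from doing so. We apply this once to the tensor product, which gives semisimplicity at generic points, and once to convolution on a vector bundle, which gives purity of intermediate extensions. The simplest instance needs no sheaves. It concerns the hard Lefschetz property, which is imposed as an additional axiom on Weil cohomologies in \cite{Kle} and \cite{BVK}.

\begin{thm*}[Theorem \ref{thm:HL}]
Let $\HH$ be a Weil cohomology satisfying weak Lefschetz. Assume that a class of degree $<\dim W$ on a smooth projective variety $W$ vanishes if it vanishes on two smooth divisors whose sum is ample. Then $\HH$ satisfies hard Lefschetz.
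\end{thm*}

The proof takes a few lines. It shows that $\ell$-adic hard Lefschetz already follows from \cite{WeilI} and Artin vanishing. Over finite fields, Katz and Messing \cite{KM} deduced hard Lefschetz from weak Lefschetz by comparison with Deligne's $\ell$-adic results.

Finally, Beilinson \cite{Bei2} proved that a motivic t-structure implies the standard conjectures in characteristic zero. In positive characteristic his argument gives those of Lefschetz and K\"unneth type, and the remaining step uses the Hodge index theorem. Our method replaces that step.

\begin{thm*}[Theorem \ref{thm:D}]
Over any field, if the motivic t-structure exists, then $\ell$-adic homological equivalence coincides with numerical equivalence.
\end{thm*}

For Betti, Hodge and $\ell$-adic sheaves the conclusions of the main theorem are of course known. What is new is that they hold for every theory satisfying the axioms, and that the proof uses none of the known cases. We only obtain objects of geometric origin, and we construct neither polarisations nor filtered $\mathcal D$-modules.

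Several tools come from elsewhere. Weight structures, and the gluing of a t-structure from generic points, are as in Bondarko's work \cite{Bon1,Bon2}. In \cite{Bon2} he obtains a motivic decomposition theorem from conjectures over fields and the theory of $\ell$-adic perverse sheaves. Minimal weight decompositions are used as in the work of Wildeshaus \cite{Wil}. Our cells are those of the basic lemma of Beilinson and Nori \cite{Bei1,Nor}. Affine vanishing is used as an axiom on cohomology theories by Ayoub in \cite{Ayo2}.

\subsection*{Organisation of the paper}
Section~\ref{sec:recollections} recalls motivic modules and their weights. Section~\ref{sec:powers} contains the argument with tensor powers. Section~\ref{sec:affine} passes from affine vanishing for constant coefficients to statements with coefficients, and does not use weights. The main theorem is proved in Section~\ref{sec:decomposition}. Section~\ref{sec:comparison} treats motivic Hodge modules and the motivic t-structure.

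\section{Recollections on motivic modules}\label{sec:recollections}

We fix an algebraically closed field $k$. A variety is a separated $k$-scheme of finite type. We write $\DM(X)$ for the $\infty$-category of motives with rational coefficients over $X$, and $\DM_c(X)$ for its compact objects \cite{CD}.

\subsection{Cohomology theories with weights}

Let $\cD$ be a small, idempotent complete, stable symmetric monoidal $\infty$-category in which every object is dualisable. Suppose it has a bounded t-structure with heart $\cT$, and that we are given exact symmetric monoidal functors
\[\DM_c(k)\xrightarrow{\ \rho\ }\cD\xrightarrow{\ \omega\ }\mathrm{D}^b(K),\]
where $K$ is a field of characteristic zero and $\omega$ is conservative and t-exact. Then $\cT$ is Tannakian. For a variety $\pi_X\colon X\to\operatorname{Spec}k$ we put $\HH^i(X)=\HH^i(\rho(\pi_{X*}\un))\in\cT$.

\begin{defi}\label{def:theory}
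A \emph{cohomology theory with weights} consists of such data, together with an integer, the weight, attached to each isomorphism class of simple objects of $\cT$. Writing $\cT_a$ for the finite sums of simple objects of weight $a$, we require:
\begin{enumerate}
\item $\un\in\cT_0$, $\un(-1)\in\cT_2$, $\cT_a\otimes\cT_b\subset\cT_{a+b}$ and $\cT_a^\vee=\cT_{-a}$;
\item $\Hom(A,B[i])=0$ for $A\in\cT_a$, $B\in\cT_b$ and $i>a-b$;
\item $\HH^i(X)\in\cT_i$ for $X$ smooth and projective.
\end{enumerate}
It satisfies \emph{affine vanishing} if $\HH^i(X)=0$ for every affine variety $X$, possibly singular, and every $i>\dim X$.
\end{defi}

By \cite[Proposition 1.4.2]{Bon2}, the sums of objects $A[-a]$ with $A\in\cT_a$ form the heart of a weight structure on $\cD$, and $\cT$ has an exact weight filtration $W$. An object has weights $\geqslant w$ if and only if the simple constituents of its $\HH^i$ have weights $\geqslant w+i$ for all $i$, and likewise for $\leqslant w$.

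\begin{ex}\label{ex:weil}
Let $\HH$ be any Weil cohomology of smooth projective varieties, with coefficients in $K$. Let $\cD$ be the bounded derived category of finite-dimensional graded $K$-vector spaces, the weight being the grading. The weight complex functor $\DM_c(k)\to \mathrm{K}^b(\mathrm{Chow}(k))$ is symmetric monoidal \cite{Aok}. Composing it with $\HH$ gives a theory with weights, whose cohomology is the $E_2$-page of the weight spectral sequence.

This theory satisfies affine vanishing if $\HH$ comes from a mixed Weil cohomology \cite{CD2} which satisfies it and whose weight spectral sequences degenerate at $E_2$. This is the case for Betti and $\ell$-adic cohomology. Over $\overline{\mathbb F}_p$ the degeneration is automatic. Indeed affine vanishing implies weak Lefschetz, so by \cite{KM} different rows of the spectral sequence have no Frobenius eigenvalue in common.
\end{ex}

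\begin{ex}\label{ex:hodge}
For $k=\C$, let $\cD$ be the bounded derived category of graded polarisable mixed Hodge structures, and let $\rho$ be the Hodge realisation over a point \cite{Dre}. One may also replace $\cD$ by the thick subcategory generated by the image of $\rho$. Both theories satisfy affine vanishing, and their construction only involves Deligne's Hodge theory of varieties.
\end{ex}

\subsection{Operations and weights}

Fix a theory with weights. The category of \emph{motivic modules} on $X$ is
\[\D(X)=\DM(X)\otimes_{\DM(k)}\operatorname{Ind}(\cD).\]
Its subcategory $\D_c(X)$ of compact, or \emph{constructible}, objects is generated as a thick subcategory by the $M\otimes T$ with $M\in\DM_c(X)$ and $T\in\cT$. We write $\RG(X,-)=\pi_{X*}$. The \emph{stalks} of $N\in\D_c(X)$ are the objects $N_s=s^*N\in\cD$, for $s$ a closed point.

As $\DM(k)$ is rigid, the operations extend from $\DM$ to $\D$ by linearity; see \cite{Dre} and \cite[\S 2]{Tub}. The following properties are inherited from $\DM$, by checking them on generators.
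\begin{itemize}
\item The functors $f^*,f_*,f_!,f^!$ preserve colimits and constructible objects. They satisfy base change, localisation and purity, and Verdier duality $\DD$ is an involution of $\D_c(X)$. Finite radicial covers induce equivalences \cite{CD}.
\item These functors, and $\DD$, commute with the external product $\boxtimes$ over $k$ \cite{JY}.
\item For $Z$ irreducible, put $\cC_Z=\operatorname{colim}_U\D_c(U)$, over the dense open subsets $U$ of $Z$. This category is generated as a thick subcategory by the $T\otimes f_*\un$, where $f$ is smooth and projective over a finite radicial cover of some $U$. In particular all its objects are dualisable. This follows from continuity and de Jong's alterations \cite{CD}.
\end{itemize}

The categories $\DM_c(X)$ carry the Chow weight structure \cite{Heb}, and $\rho$ is weight-exact. If $M,M'\in\DM_c(X)$ are pure of weight $0$, then $\pi_{X*}\underline{\Hom}(M,M')$ has weights $\geqslant0$. So there are no morphisms of positive degree between the objects $M\otimes A[-a]$ with $A\in\cT_a$. By \cite[Theorem 4.3.2]{Bon1}, they generate the heart of a bounded weight structure on $\D_c(X)$. Our convention is that $[1]$ raises weights by one.

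As for motives, $f^*$, $f_!$ and $\otimes$ preserve weights $\leqslant0$, the functors $f_*$ and $f^!$ preserve weights $\geqslant0$, and $\DD$ exchanges the two conditions. It follows that, for dualisable objects on a smooth variety, tensor products and stalks preserve both conditions.

\begin{lem}\label{lem:KS}
Every object of $\D_c(X)$ is a finite sum of indecomposable objects, and an endomorphism of an indecomposable object is nilpotent or invertible. If $M$ is pure and $j$ is an open immersion, then $\End(M)\to\End(j^*M)$ is surjective.
\end{lem}
\begin{proof}
For $N\in\D_c(X)$, put $E=\RG(X,\underline{\Hom}(N,N))\in\cD$. Then $\End(N)=\Hom(\un,E)$ maps to $\Hom(\un,\HH^0E)$, which is a finite-dimensional algebra over the field $\End_\cD(\un)$. An element of the kernel factors through $\tau_{\leqslant-1}E$. Hence a product of $m$ such elements factors through an object of $\cD^{\leqslant-m}$, and vanishes for $m$ large. So $\End(N)$ is semiprimary, which gives the first assertion.

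If $i$ is the closed complement of $j$, the obstruction to extending an endomorphism of $j^*M$ lies in $\Hom(i^*M,i^!M[1])$. This group vanishes by weights.
\end{proof}

In particular, the restriction of an indecomposable pure object to an open subset is indecomposable or zero, and the first assertion also holds for pure objects of $\cC_Z$.

\section{Weights and tensor powers}\label{sec:powers}

\subsection{The hard Lefschetz theorem}

The following result is not needed later, but it shows the argument in its simplest form. We omit Tate twists.

\begin{thm}\label{thm:HL}
Let $\HH$ be a Weil cohomology satisfying weak Lefschetz. Assume that
\[\HH^i(W)\to\HH^i(D_1)\oplus\HH^i(D_2)\]
is injective for $i<\dim W$, whenever $W$ is smooth projective and $D_1,D_2$ are smooth divisors with $D_1+D_2$ ample. Then $\HH$ satisfies hard Lefschetz.
\end{thm}
\begin{proof}
Let $X$ be smooth projective of dimension $n$, with hyperplane class $L$. By Poincar\'e duality, it suffices to show that a class $v\in\HH^{n-r}(X)$ with $L^rv=0$ is zero. Write $h$ for the hyperplane class of a projective space. Replacing $(X,L,v)$ by
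\[\Big(X\times\PP^{r-1},\ L+h,\ \sum_{a=0}^{r-1}(-L)^ah^{r-1-a}v\Big),\]
we may assume that $r=1$.

Let $Y\subset X\times\PP^1$ be a smooth hyperplane section of class $L+h$. The Gysin map $\HH^{n+1}(Y)\to\HH^{n+3}(X\times\PP^1)$ is dual to restriction in degree $n-1$, so it is injective. It sends $(vh)|_Y$ to $(L+h)vh=0$. Hence $(vh)|_Y=0$.

The two inverse images of $Y$ in $X\times X\times\PP^1$ are smooth divisors with ample sum. The class $v\otimes v\otimes h$ vanishes on both, and has degree $2n<2n+1$. So it is zero, and $v=0$.
\end{proof}

Both hypotheses follow from weights and affine vanishing. By duality, $\HH^i_c(W\smallsetminus D)=0$ for $D$ ample and $i<\dim W$. This gives weak Lefschetz and the injectivity of $\HH^i(W)\to\HH^i(D_1\cup D_2)$. The kernel of the further restriction to $D_1\sqcup D_2$ is a quotient of $\HH^{i-1}(D_1\cap D_2)$, so it has weights $<i$.

\subsection{A splitting lemma}

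Let $(\cC,\otimes,\delta)$ be a tensor triangulated category with unit $\delta$. Let $\cW$ be a class of objects that contains $\delta$ and is stable under $\otimes$, extensions and $[1]$. In practice $\cW$ consists of the objects of weights $\geqslant0$. Consider an exact triangle
\[M\xrightarrow{\ a\ }\delta\xrightarrow{\ c\ }C\qquad\text{with }M\in\cW.\]

\begin{lem}\label{lem:split}
Let $\gamma$ be a homological functor on $\cC$ that vanishes on $\cW[1]$. Then $\gamma(c)$ and $\gamma(c^{\otimes m})$ have the same kernel for all $m\geqslant1$.
\end{lem}
\begin{proof}
We have $C\in\cW$. Let $F_m$ be the fibre of $c^{\otimes m}$. Then $F_1=M$, and $F_{m+1}$ is an extension of $M\otimes C^{\otimes m}$ by $F_m$. So $F_m\in\cW$ for all $m$. Consider
\[M\xrightarrow{\ \id\otimes c^{\otimes m}\ }M\otimes C^{\otimes m}\xrightarrow{\ a\otimes\id\ }C^{\otimes m}.\]
The composite is $c^{\otimes m}\circ a=0$. The cone of the first map is $M\otimes F_m[1]$, so $\gamma$ sends the first map to an epimorphism. Hence $\gamma(a\otimes\id)=0$. Therefore $\gamma(c\otimes\id)\colon\gamma(C^{\otimes m})\to\gamma(C^{\otimes(m+1)})$ is injective.
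\end{proof}

Suppose now that $\Gamma\colon\cC\to\cD$ is an exact functor with $\Hom(\delta,-)\simeq\Hom(\un,\Gamma(-))$, and that $\Gamma$ sends $\cW$ to objects of weights $\geqslant0$. A map $u\colon\delta\to N$ then has a \emph{class} $[u]\colon\un\to\HH^0\Gamma(N)$.

\begin{cor}\label{cor:split}
If $[c^{\otimes m}]=0$ for some $m\geqslant 1$, there is a map $\sigma\colon\delta\to M$ with $[a\sigma]=[\id_\delta]$.
\end{cor}
\begin{proof}
Lemma~\ref{lem:split}, applied to $\gamma=W_0\HH^0\Gamma$, gives $[c]=0$. So $[\id_\delta]$ lands in the image of $\gamma(a)$. The object $\gamma(M)$ is pure of weight $0$, hence semisimple, so $[\id_\delta]$ lifts to a map $\un\to\HH^0\Gamma(M)$. The obstruction to lifting this map to $\tau_{\leqslant0}\Gamma(M)$ lies in $\Hom(\un,(\tau_{<0}\Gamma(M))[1])$. This group vanishes because $\tau_{<0}\Gamma(M)$ has weights $\geqslant0$.
\end{proof}

We will apply this with $\Gamma(\delta)=\RG(Z,\un)$ for a variety $Z$. The conclusion then implies that $a\sigma$ is the identity on every stalk.

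\section{Consequences of affine vanishing}\label{sec:affine}

In this section and the next we assume that the theory satisfies affine vanishing.

\subsection{Objects built from affine pairs}

\begin{defi}
Let $\cA^{\leqslant0}(X)\subset\D(X)$ be the subcategory generated under colimits and extensions by the objects
\[T\otimes f_*u_!\un_V[\dim V],\]
where $T\in\cT$, $u\colon V\to W$ is an open immersion and $f\colon W\to X$ is affine. We put $\cA^{\leqslant a}=\cA^{\leqslant0}[-a]$.
\end{defi}

These categories are stable under retracts and Tate twists.

\begin{lem}\label{lem:A}
\begin{enumerate}
\item The categories $\cA^{\leqslant a}$ are stable under \'etale pullbacks and affine direct images, and $\cA^{\leqslant a}\boxtimes\cA^{\leqslant b}\subset\cA^{\leqslant a+b}$.
\item If $X$ is affine and $N\in\cA^{\leqslant a}(X)$, then $\RG(X,N)$ lies in degrees $\leqslant a$.
\item If the source of $g\colon V\to X$ is a union of $r$ open subsets that are affine over $X$, then $g_*\cA^{\leqslant a}\subset\cA^{\leqslant a+r-1}$.
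\item If $i\colon Y\to X$ is an open and closed part of the zero locus of $r$ functions, then $i_*i^!\cA^{\leqslant a}\subset\cA^{\leqslant a+r}$.
\end{enumerate}
\end{lem}
\begin{proof}
Assertion 1 is checked on generators. For 2, we may assume that $V$ is dense in the affine variety $W$. Then $\RG(W,u_!\un)$ is the fibre of $\RG(W,\un)\to\RG(W\smallsetminus V,\un)$, and lies in degrees $\leqslant\dim V$ by affine vanishing. Assertion 3 follows from 1 by Mayer--Vietoris, and 4 follows from 3 by localisation.
\end{proof}

Let $Z$ be affine and \'etale over $\A^e$. Put $E=Z\times\A^n$, with zero section $i\colon Z\to E$. Let $\Delta\colon E\times_ZE\to E\times E$ be the inclusion and $\Sigma\colon E\times_ZE\to E$ the addition. On $\D_c(E)$ we define
\[M*N=\Sigma_*\Delta^!(M\boxtimes N)(e)[2e],\qquad\delta=i_*\un,\qquad\Gamma(N)=\RG(Z,i^!N).\]
The duality $\DD(-)(-e)[-2e]$ turns $*$ into the usual convolution $\Sigma_!\Delta^*(-\boxtimes-)$. So $*$ is a tensor structure with unit $\delta$, and it preserves weights $\geqslant0$.

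\begin{lem}\label{lem:conv}
We have $\cA^{\leqslant e+a}*\cA^{\leqslant e+b}\subset\cA^{\leqslant e+a+b}$, and $\Gamma$ sends $\cA^{\leqslant a}$ to degrees $\leqslant a+n$.
\end{lem}
\begin{proof}
The image of $\Delta$ is open and closed in $E\times_{\A^e}E$, which is defined by $e$ equations. The map $\Sigma$ extends to the affine morphism $E\times E\to E$, $((z,x),(z',x'))\mapsto(z,x+x')$. The zero section is defined by $n$ equations. Now apply Lemma~\ref{lem:A}.
\end{proof}

For $n=0$ and dualisable objects, $M*N\simeq M\otimes N$ by purity.

\subsection{Cells}

Let $U$ be an integral variety. Let $W\subset\PP^N_U$ be a closed subscheme, smooth over $U$ of relative dimension $d$. Let $H,H'$ be hyperplane sections of $W$ that are smooth over $U$ and form a relative normal crossing divisor. The associated \emph{cell} is
\[G=f_*u_!\un[d],\qquad W\smallsetminus(H\cup H')\xrightarrow{\ u\ }W\smallsetminus H\xrightarrow{\ f\ }U.\]
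In positive characteristic we allow these data to be defined over a finite radicial cover of $U$.

By localisation and purity, $G$ is an iterated extension of twists and shifts of the direct images of $\un$ from $W$, $H$, $H'$ and $H\cap H'$. It is therefore dualisable and compatible with base change. By transversality, its dual is the cell with $H$ and $H'$ exchanged, twisted by $(d)$. By Lemma~\ref{lem:A}, the stalks of $G$ and of $G^\vee$ lie in degrees $\leqslant0$. Hence they lie in degree $0$.

Let $\cG(U)$ be the class of retracts of finite sums of objects $T\otimes G_1\otimes\dots\otimes G_m$, where $T\in\cT$, $m\geqslant0$ and the $G_a$ are cells. It is stable under tensor products, duals and exterior powers. An object of the thick subcategory generated by $\cG(U)$ is called \emph{cellular}. By Bertini's theorem and induction on $d$, every constructible object becomes cellular on a dense open subset.

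\begin{prop}\label{prop:collar}
Let $\bar U$ be an integral variety of dimension $e$, and let $j\colon U\to\bar U$ be the complement of an effective Cartier divisor $D$. Then $j_!G\in\cA^{\leqslant e}(\bar U)$ for all $G\in\cG(U)$.
\end{prop}

The point is to find a model over $\bar U$ that does not degenerate along the hyperplane at infinity. We use Elkik's lemma \cite{Elk} in the following form \cite[Proposition 5.4.13]{GR}. Let $R$ be a Noetherian ring, $t\in R$, and let $J\subset R[y_1,\dots,y_l]$ be an ideal such that $(R[y]/J)[1/t]$ is smooth over $R$. Then there is an integer $\nu$ with the following property. Let $(B,I)$ be a henselian pair over $R$ without $t$-torsion, and let $n>2\nu$. Every solution of $J$ modulo $t^nI$ in $B^l$ is congruent modulo $t^{n-\nu}I$ to a true solution.

\begin{proof}
Finite direct images preserve $\cA^{\leqslant e}$. After normalising $\bar U$ in a purely inseparable extension, we may thus assume that our cells are defined over $U$.

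\emph{Step 1: a model.} Let $W\subset\PP^N_U$ be smooth over $U$, with $H=W\cap\{x_0=0\}$ a smooth relative divisor. Let $t$ be a local equation of $D$, and let $\mu\geqslant0$. Consider the projective bundle over $\bar U$ with local homogeneous coordinates $x_0'=x_0/t^\mu,x_1,\dots,x_N$, and let $\bar W$ be the schematic closure of $W$ in it. Put $\bar H=\bar W\cap\{x_0'=0\}$. Then $\bar W\smallsetminus\bar H$ is affine over $\bar U$.

We claim that for $\mu$ large, the pair $(\bar W,\bar H)$ is \'etale locally along $\bar H$ isomorphic over $\bar U$ to $(\bar H\times\A^1,\bar H\times0)$. We work over an affine open subset $\operatorname{Spec}R$ of $\bar U$, in a chart $x_i\neq0$ with $i\geqslant1$. Put $h=x_0'/x_i$, and let $y$ denote the other affine coordinates. The ring $B$ of $\bar W$ is the $R$-algebra generated by $y$ and $h$ inside the ring of $W$. Let $J\subset R[y]$ be the ideal of polynomials vanishing on $H$. Its generators are divisible on $W$ by $x_0/x_i=t^\mu h$. So there is an integer $b$, independent of $\mu$, with
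\[J(y)\subset t^{\mu-b}hB.\]
For $\mu\geqslant b$ we get a surjection $R[y]/J\to B/h$. It is bijective, as $R[y]/J$ embeds in the ring of $H$.

Apply Elkik's lemma to the henselisation of $B$ along $(h)$. For $\mu$ large, it gives an \'etale neighbourhood of $\bar H$ in $\bar W$ with a retraction $r$ onto $\bar H$ over $R$. Since $h$ is not a zero divisor, the map $(r,h)$ to $\bar H\times\A^1$ induces an isomorphism on the completions along $\bar H$. It is therefore \'etale along $\bar H$, which proves the claim.

\emph{Step 2.} We may assume that $G=G_1\otimes\dots\otimes G_m$, where $G_a$ is the cell of $(W_a,H_a,H_a')$. Choose $\mu$ so large that Step 1 applies to all the pairs $(W_a,H_a)$ and $(H_a',H_a\cap H_a')$. Products below are taken over $\bar U$. Consider
\[V=\prod_a\big(W_a\smallsetminus(H_a\cup H'_a)\big)\xrightarrow{\ u\ }\prod_a(\bar W_a\smallsetminus\bar H_a)\xrightarrow{\ v\ }\prod_a\bar W_a\xrightarrow{\ \bar f\ }\bar U.\]
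The morphism $\bar fv$ is affine, so $\bar G=\bar f_*v_*u_!\un[\dim V-e]$ lies in $\cA^{\leqslant e}(\bar U)$. By transversality, $j^*\bar G\simeq G$. As $\bar f$ is proper, it remains to show that $v_*u_!\un$ vanishes over $D$.

The object $u_!\un$ is an iterated extension of shifts of the extensions by zero of the constant objects on $\prod_a(V_a\smallsetminus H_a)$, where $V_a\in\{W_a,H'_a\}$. By Step 1, the restriction of $v$ to $\prod_a\bar V_a$ is \'etale locally of the form $Y\times\mathbb G_m^l\to Y\times\A^l$, where the map to $\bar U$ factors through $Y$. By the K\"unneth formula, the direct image of the corresponding object is then the external product of $j_!\un\in\D(Y)$ with an object on $\A^l$. It vanishes over $D$.
\end{proof}

\subsection{Stalks of cellular objects}

Let $U\subset\A^e$ be a nonempty principal open subset, and write $\cG=\cG(U)$. Fix a closed point $s\in U$. Let $\omega_s\colon\D(U)\to\mathrm D(K)$ be the colimit preserving extension of $N\mapsto\omega(N_s)$. We use the same notation for an object of $\cD$ and its pullback to $U$.

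For $G\in\cG$, put $P=\pi_{U!}G(e)[2e]\in\cD$. The unit of the adjunction $(\pi_{U!},\pi_U^!)$ gives a triangle
\[G\xrightarrow{\ \alpha\ }P\longrightarrow\Phi\]
on $U$, and $\alpha$ induces bijections $\Hom_\cD(P,\un[i])\simeq\Hom(G,\un[i])$.

\begin{lem}\label{lem:Phi}
The object $\RG(U,\Phi^{\otimes m})$ lies in degrees $\leqslant e-m$, and $P$ lies in degrees $\leqslant0$. Moreover $\Hom(G,\un[i])=0$ for $i<0$, and a map $G\to\un$ with zero stalk at $s$ is zero.
\end{lem}
\begin{proof}
We may assume that $e>0$. Let $j\colon U\to\PP^e$ be the inclusion. Let $V\subset\PP^e\times U$ be the complement of the diagonal, with projection $g\colon V\to U$. The localisation triangle of $\mathrm{pr}_1^!j_!G$ along the diagonal gives
\[\Phi\simeq g_*\big((j_!G\boxtimes\un_U)|_V\big)(e)[2e].\]
The variety $V$ is the union of the $e$ affine open subsets $\{x_i\neq y_ix_0\}$, where $y$ denotes the coordinates on $U$. So $\Phi\in\cA^{\leqslant e-1}(U)$, by Proposition~\ref{prop:collar} and Lemma~\ref{lem:A}. Since $\Phi$ is dualisable, Lemma~\ref{lem:conv} gives $\Phi^{\otimes m}\in\cA^{\leqslant e-m}(U)$, whence the first assertion.

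The point $s$ is defined by $e$ equations. So $\Phi_s\simeq s^!\Phi(e)[2e]$ lies in degrees $\leqslant-1$ by Lemma~\ref{lem:A}. Hence $P$ lies in degrees $\leqslant0$ and $G_s\to\HH^0(P)$ is surjective. The other assertions follow.
\end{proof}

Let $\cL\subset\D(U)$ be the localising subcategory generated by $\cG$. We give it the t-structure for which $\cL^{\leqslant0}$ is generated by $\cG$ under colimits and extensions, and we write $\mathcal H^i$ for its cohomology functors. The tensor product and $\omega_s$ are right t-exact. Since $\cG$ is stable under tensor products and duals, Lemma~\ref{lem:Phi} shows that $\cG$ lies in the heart $\cL^\heartsuit$ and that $\omega_s$ is faithful on $\cG$.

\begin{lem}\label{lem:simple}
The object $\un$ is simple in $\cL^\heartsuit$.
\end{lem}
\begin{proof}
A nonzero object of $\cL^\heartsuit$ receives a nonzero map from some $G\in\cG$. So it suffices to show that a nonzero map $\epsilon\colon G\to\un$ is an epimorphism. Let $q\colon\un\to Q$ be its cokernel. By right exactness, $\mathcal H^0(Q^{\otimes m})=Q$ as quotients of $\un$.

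Write $\epsilon=\lambda\alpha$, with $\lambda\colon P\to\un$ in $\cD$. Since $\lambda\neq0$, the map $\HH^0(\lambda)$ is surjective, and the cone of $\lambda^{\otimes m}$ lies in $\cD^{\leqslant-1}$. As $q\lambda$ factors through $\Phi$, the map $q\circ\lambda^{\otimes m}\colon P^{\otimes m}\to Q$ factors through $\Phi^{\otimes m}$. By adjunction, the composite
\[P^{\otimes m}\xrightarrow{\ \lambda^{\otimes m}\ }\un\xrightarrow{\ q\ }\RG(U,Q)\]
factors through $\RG(U,\Phi^{\otimes m})$. The object $\RG(U,Q)$ lies in degrees $\geqslant0$, because $\cT\subset\cG$. So the composite vanishes for $m>e$, by Lemma~\ref{lem:Phi}. Then $q$ factors through the cone of $\lambda^{\otimes m}$, and $q=0$.
\end{proof}

Consequently, a nonzero map $\epsilon\colon N\to\un$ with $N\in\cL^{\leqslant0}$ has its cone in $\cL^{\leqslant-1}$, and $\omega_s(\epsilon)$ has a section.

\begin{prop}\label{prop:exact}
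On the Serre subcategory of $\cL^\heartsuit$ generated by $\cG$, the functor $\omega_s$ takes values in degree $0$, and it is exact and faithful.
\end{prop}
\begin{proof}
We use Cramer's rule. Let $A$ be a subobject of $G\in\cG$, with quotient $p\colon G\to B$. High exterior powers of $G$ vanish, because their stalks do. So there is a largest $r\geqslant0$ for which $A^{\otimes r}\to\Lambda^rG$ is nonzero. Put $N=A^{\otimes r}\otimes(\Lambda^rG)^\vee$, and let $\epsilon\colon N\to\un$ be the resulting nonzero map.

Exterior product followed by contraction gives a map
\[\theta\colon N\otimes G\to\Lambda^{r+1}G\otimes(\Lambda^rG)^\vee\to G.\]
In the notation of linear algebra, it sends $x_1\otimes\dots\otimes x_r\otimes\varphi\otimes y$ to
\[\varphi(x_1\wedge\dots\wedge x_r)\,y-\sum_{i=1}^r\varphi(x_1\wedge\dots\wedge x_{i-1}\wedge y\wedge x_{i+1}\wedge\dots\wedge x_r)\,x_i.\]
Each term of the sum factors through $A$, so $p\theta=\epsilon\otimes p$. By the maximality of $r$, the map $\theta$ vanishes on $N\otimes A$. It thus induces $\bar\theta\colon N\otimes B\to G$. Since $\mathcal H^0(N\otimes G)\to\mathcal H^0(N\otimes B)$ is an epimorphism, we get
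\[p\,\bar\theta=\epsilon\otimes\id_B.\]
As $\omega_s(\epsilon)$ has a section, $\omega_s(B)$ is a retract of $\omega_s(G)$, and lies in degree $0$.

Now let $B'\subset B$ be a nonzero subobject. Then $\omega_s(B')$ is the fibre of $\omega_s(B)\to\omega_s(B/B')$, so it lies in degrees $\geqslant0$, hence in degree $0$. The map $\epsilon\otimes\id_{B'}$ is surjective on $\mathcal H^0$, so $\bar\theta$ is nonzero on $N\otimes B'$. This gives a nonzero map $N\otimes B'\otimes G^\vee\to\un$. Its image under $\omega_s$ has a section, so $\omega_s(B')\neq0$.

Thus $\omega_s$ sends nonzero subquotients of objects of $\cG$ to nonzero vector spaces in degree $0$. Every object of the Serre subcategory is a finite extension of such subquotients, and the proposition follows.
\end{proof}

\begin{cor}\label{cor:cellular}
Let $N$ be cellular on $U$.
\begin{enumerate}
\item We have $N\in\cL^{\leqslant0}$ if and only if $N_s\in\cD^{\leqslant0}$, and likewise for $\geqslant0$. If $N_s=0$ then $N=0$.
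\item For a morphism $f$ of cellular objects, the vanishing of $\omega_s(f)$ does not depend on $s$.
\item If $c\colon\un\to N$ satisfies $\omega_s(c)=0$, the class of $c^{\otimes m}$ in $\HH^0\RG(U,N^{\otimes m})$ vanishes for $m>e$.
\end{enumerate}
\end{cor}
\begin{proof}
The object $N$ is bounded in $\cL$, and the $\mathcal H^i(N)$ lie in the Serre subcategory of Proposition~\ref{prop:exact}. Hence $\HH^i(\omega_sN)=\omega_s(\mathcal H^iN)$, which gives 1 and 2. In 3 we get $\mathcal H^0(c)=0$, so $c$ factors through $\tau_{\leqslant-1}N$. Thus $c^{\otimes m}$ factors through an object of $\cL^{\leqslant-m}\subset\cA^{\leqslant e-m}(U)$, and Lemma~\ref{lem:A} applies.
\end{proof}

\section{Perverse motivic modules}\label{sec:decomposition}

\subsection{Generic points}

For an object of $\cC_Z$, a condition on stalks is understood to hold at all closed points of some dense open subset of $Z$.

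\begin{prop}\label{prop:generic}
Let $Z$ be an irreducible variety. The objects with stalks in $\cD^{\leqslant0}$ and those with stalks in $\cD^{\geqslant0}$ form a bounded t-structure on $\cC_Z$, whose heart has finite length. An object of $\cC_Z$ has weights $\leqslant w$ if and only if its stalks do.
\end{prop}
\begin{proof}
In the first three steps $Z=\A^e$. We shrink $U\subset\A^e$ as needed, so that all objects under consideration are cellular.

\emph{Step 1. Let $f\colon M\to M'$ be a map between indecomposable pure objects of the same weight, with $\omega_s(f)\neq0$. Then $f$ is an isomorphism.}

Let $a\colon M\otimes M'^\vee\to\un$ be the corresponding map, and let $c\colon\un\to C$ be the map to its cone. Since $\omega_s(a)\neq0$, we have $\omega_s(c)=0$. By Corollary~\ref{cor:cellular}, we may apply Corollary~\ref{cor:split} to the category of dualisable objects on $U$, with $\Gamma=\RG(U,-)$. We get a map $g\colon M'\to M$ such that $gf$ has nonzero trace on stalks. So $gf$ is not nilpotent, and it is invertible by Lemma~\ref{lem:KS}. As $M'$ is indecomposable, $f$ is an isomorphism.

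\emph{Step 2. Every $N\neq0$ receives a map from a nonzero pure object that is injective on the cohomology of stalks.}

Let $w$ be the largest integer such that $N$ has weights $\geqslant w$. Choose a triangle $N'\to M\to N$, with $M$ pure of weight $w$ and $N'$ of weights $\geqslant w$, in which $M$ has as few indecomposable summands as possible. Then $M\neq0$. Choose also a triangle $M'\to N'\to N''$, with $M'$ pure of weight $w$ and $N''$ of weights $>w$.

The object $\HH^i(M_s)$ is pure of weight $w+i$, whereas $\HH^i(N''_s)$ has larger weights. So the kernel of $\HH^i(M_s)\to\HH^i(N_s)$ is the image of $\HH^i(M'_s)$. Suppose it is nonzero. By Step 1, some indecomposable summand of $M'$ then maps to $M$ by a split monomorphism. Its map to $N$ is zero, so we can remove it from both $N'$ and $M$. This contradicts the choice of $M$.

\emph{Step 3. The case $Z=\A^e$.}

Let $\cP_w$ be the category of pure objects of weight $w$ with stalks in degree $0$. By Step 2 and induction on the rank, every object with stalks in degree $0$ is an iterated extension of objects of the $\cP_w$. This applies to the objects of $\cG(U)$. So the $\cP_w$ generate $\cC_Z$ as a thick subcategory.

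By Corollary~\ref{cor:cellular} and Proposition~\ref{prop:exact}, there are no maps of negative degree between objects of the $\cP_w$, and maps of degree zero are detected on stalks. It follows that $\Hom(\cP_w,\cP_{w'})=0$ for $w\neq w'$, and that $\cP_w$ is semisimple abelian, by Step 1. By weights, $\Hom(\cP_w,\cP_{w'}[i])=0$ for $i>w-w'$.

Under these conditions, the triangulated category generated by the $\cP_w$ has a bounded t-structure whose heart consists of the iterated extensions of objects of the $\cP_w$ \cite[Proposition 1.4.2(IV)]{Bon2}. A triangulated category with a bounded t-structure is idempotent complete \cite{LC}, so this category is $\cC_Z$. The simple objects of the heart are pure, and their stalks are nonzero, in degree $0$ and of the same weight. This gives both descriptions in terms of stalks.

\emph{Step 4. The general case.}

After shrinking the reduced variety $Z$, choose a finite \'etale map $\pi\colon Z\to U\subset\A^e$. Every object $N$ is naturally a retract of $\pi^*\pi_*N$, and the stalks of $\pi_*N$ are sums of stalks of $N$. So $\pi_*$ is faithful, and it detects weights as well as the conditions on stalks. This gives the orthogonality axiom and the assertion on weights.

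The object $\pi^*\pi_*N$ has a truncation triangle, pulled back from $U$. By orthogonality, the idempotent that defines $N$ extends uniquely to this triangle. Its image is a truncation triangle for $N$. Boundedness and finite length follow by applying $\pi_*$.
\end{proof}

\subsection{The perverse t-structure}

Let $\pD^{\leqslant0}(X)$ consist of the $N\in\D_c(X)$ such that, for all $i$, the closure of $\{s\mid\HH^i(N_s)\neq0\}$ has dimension $\leqslant-i$. Equivalently, the restriction of $N$ to $\cC_Z$ lies in degrees $\leqslant-\dim Z$, for every irreducible closed $Z\subset X$. We put $\pD^{\geqslant0}(X)=\DD(\pD^{\leqslant0}(X))$.

\begin{thm}\label{thm:perverse}
These subcategories form a bounded t-structure on $\D_c(X)$. If $X$ is affine, then
\[\pD^{\leqslant0}(X)=\cA^{\leqslant0}(X)\cap\D_c(X).\]
In particular, $f_*$ is right t-exact for every affine morphism $f$.
\end{thm}
\begin{proof}
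We use Noetherian induction throughout. Let $j\colon U\to X$ be a smooth irreducible open subset, which we shrink as needed, and let $i$ be its complement. An object lies in $\pD^{\leqslant0}$ if and only if its images under $j^*$ and $i^*$ do, and dually for $\pD^{\geqslant0}$.

Let $A\in\pD^{\leqslant0}$ and $B\in\pD^{\geqslant1}$. A map $A\to B$ vanishes on some $U$, by Proposition~\ref{prop:generic}. It then comes from a map $i^*A\to i^!B$, which is zero by induction.

Given $N$, Proposition~\ref{prop:generic} provides a perverse truncation triangle for $j^*N$, with dualisable terms, on some $U$. As in \cite[Th\'eor\`eme 1.4.10]{BBD}, let $N_1$ be the fibre of $N\to j_*{}^p\tau_{>0}j^*N$, and let $N_2$ be the fibre of $N_1\to i_*{}^p\tau_{>0}i^*N_1$. Then $N_2\in\pD^{\leqslant0}$, and the cone of $N_2\to N$ lies in $\pD^{\geqslant1}$. Boundedness follows by the same induction.

Now let $X$ be affine and $N\in\pD^{\leqslant0}(X)$. To prove that $N\in\cA^{\leqslant0}$, it suffices to treat $j_!j^*N$. By Noether normalisation of the closure of $U$, we may assume that $U$ is principal in its closure, and that there is a finite \'etale map $\pi$ from $U$ to a principal open subset of $\A^e$. We may also assume that $\pi_*j^*N$ is cellular, with stalks in degrees $\leqslant-e$. It then lies in $\cL^{\leqslant-e}$ by Corollary~\ref{cor:cellular}. Since $\pi^*$ preserves cells, Proposition~\ref{prop:collar} gives $j_!\pi^*\pi_*j^*N\in\cA^{\leqslant0}$. This object has $j_!j^*N$ as a retract.

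Conversely, let $N\neq0$ be constructible and in $\cA^{\leqslant0}(X)$. Let $b$ be minimal with $N\in\pD^{\leqslant b}$. There is an irreducible closed subset $\iota\colon Z\to X$, of dimension $e$ say, such that $T=\HH^{b-e}(\iota^*N)$ is nonzero in $\cC_Z$. Replace $X$ by a small affine open subset meeting $Z$. Then $Z$ is smooth, $T$ is dualisable with stalks in degree $0$, and there is a triangle
\[N'\to N\to\iota_*T[e-b]\qquad\text{with }N'\in\pD^{\leqslant b}\subset\cA^{\leqslant b}.\]
Choose $s\in Z$ with $T_s\neq0$. After shrinking again, there is a closed subset $y\colon Y\to X$, defined by $e$ equations, with $Y\cap Z=\{s\}$. By Lemma~\ref{lem:A}, the functor $F=\RG(Y,y^!(-))[e]$ sends $\cA^{\leqslant a}$ to degrees $\leqslant a$. It sends $\iota_*T[e-b]$ to $T_s(-e)[-b]$. So $\HH^bF(N)$ surjects onto $T_s(-e)\neq0$, which forces $b\leqslant0$.

The last assertion is local on the target, and follows from Lemma~\ref{lem:A}.
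\end{proof}

By definition, direct images by closed immersions are t-exact. So is $p^*[d]$, for $p$ smooth of relative dimension $d$.

\subsection{Purity and the decomposition theorem}

We now apply the splitting lemma a second time, to convolution in the directions normal to a subvariety.

\begin{prop}\label{prop:summand}
Let $M\in\pD^{\leqslant b}(X)$ be pure of weight $0$, and let $i\colon Z\to X$ be an irreducible closed subset of dimension $e$. Let $T$ be a simple quotient of $\HH^{b-e}(i^*M)$ in the heart of $\cC_Z$. Then the composite
\[i^!M\to i^*M\to T[e-b]\]
has a section in $\cC_Z$.
\end{prop}
\begin{proof}
The statement is local at the generic point of $Z$, so we may assume that $X=\A^{e+n}$. Choose a linear map $q\colon\A^{e+n}\to\A^e$ which is \'etale on a dense affine open subset $Z^\circ$ of $Z$. The map
\[E=Z^\circ\times\ker q\to\A^{e+n},\qquad(z,x)\mapsto z+x,\]
is \'etale, and the zero section is open and closed in the inverse image of $Z$. So pulling $M$ back to $E$ does not change $i^!M\to i^*M$ over $Z^\circ$.

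We are now in the setting of Lemma~\ref{lem:conv}: we write $Z$ for $Z^\circ$, the object $M$ lives on $p\colon E\to Z$, and $i$ is the zero section. After shrinking $Z$, we may assume the following. The object $T$ is dualisable with stalks in degree $0$. The stalks of $i^*M$ lie in degrees $\leqslant b-e$, and their cohomology in degree $b-e$ surjects onto the stalks of $T$. Finally $T[e-b]$ has weights $\leqslant0$; this follows from Proposition~\ref{prop:generic}, because $i^*M$ has weights $\leqslant0$.

Put $M'=M\otimes p^*T^\vee[b-e]=\underline{\Hom}(p^*T[e-b],M)$. It has weights $\geqslant0$ and lies in $\pD^{\leqslant e}$. Evaluation gives a map
\[a\colon M'\to i_*(T\otimes T^\vee)\to i_*\un=\delta.\]
All stalks of $T$ are nonzero. Indeed their rank is the categorical dimension of $T$, which is constant because $\HH^0(Z)=\un$. To see this equality, note that $\HH^0(Z)$ embeds in the $\HH^0$ of a connected smooth projective alteration of a compactification, by localisation, purity and traces. Weak Lefschetz then shows that smooth projective varieties have no cohomology in negative degrees, and that $\HH^0=\un$ if they are connected.

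Therefore $a$ is surjective on $\HH^0$ of the stalks along $Z$. Its cone $C$ has stalks in degrees $\leqslant-1$ along $Z$, and coincides with $M'[1]$ elsewhere. So
\[C\in\pD^{\leqslant e-1}(E)\subset\cA^{\leqslant e-1}(E).\]
By Lemma~\ref{lem:conv}, $\HH^0\Gamma(C^{*m})=0$ for $m>e+n$. Corollary~\ref{cor:split}, applied to $(\D_c(E),*,\delta)$, gives a map $\sigma\colon\delta\to M'$ such that $a\sigma$ is the identity on stalks.

The map $\sigma$ corresponds to a map $T[e-b]\to i^!M$. Up to sign, $a\sigma$ is the trace of the resulting endomorphism of $T$. This endomorphism is therefore nonzero in $\cC_Z$, and it is invertible because $T$ is simple.
\end{proof}

\begin{thm}\label{thm:decomposition}
Let $X$ be a variety.
\begin{enumerate}
\item Every pure object of $\D_c(X)$ is a direct sum of shifts of simple perverse objects.
\item The perverse heart has finite length, and its simple objects are pure.
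\item An object $N$ has weights $\leqslant w$ if and only if the simple constituents of $\pH^i(N)$ have weights $\leqslant w+i$ for all $i$, and likewise for $\geqslant w$.
\item An object has weights $\leqslant w$ if and only if all its stalks do.
\item If $f\colon X\to Y$ is proper and $S$ is a simple perverse object, then $f_*S$ is a direct sum of shifts of simple perverse objects.
\end{enumerate}
\end{thm}
\begin{proof}
Let $M$ be indecomposable and pure of weight $0$, and let $b$ be minimal with $M\in\pD^{\leqslant b}$. Let $i\colon Z\to X$ be any irreducible closed subset such that $\HH^{b-e}(i^*M)\neq0$ in $\cC_Z$, where $e=\dim Z$. At least one exists.

By Proposition~\ref{prop:summand}, after removing from $X$ a proper closed subset of $Z$, the object $M$ has a direct summand $i_*T[e-b]$ with $T$ simple in $\cC_Z$. By Lemma~\ref{lem:KS}, this restriction of $M$ is indecomposable, so it equals $i_*T[e-b]$. Hence $Z$ is the support of $M$, and in particular $Z$ is unique. So the restriction of $M[b]$ to any proper closed subset of $Z$ lies in $\pD^{\leqslant-1}$.

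The same argument applies to $\DD M$. Looking at the generic point of $Z$, we see that its integer is $-b$. Thus $M[b]$ is perverse, and has no nonzero subobject or quotient supported on a proper closed subset of $Z$. As it is generically simple, it is simple. This proves 1.

Every object is an iterated extension of pure objects, and these can be taken of weights $\leqslant w$, or $\geqslant w$, if the object has this property. So 2 and 3 follow from 1. Assertion 4 follows from Proposition~\ref{prop:generic} by Noetherian induction, because $j_!$ and $i_*$ preserve weights $\leqslant w$. For 5, the object $S$ is pure by 2, so $f_*S=f_!S$ is pure, and 1 applies.
\end{proof}

In particular, a pure perverse object is semisimple, and its intermediate extension along an open immersion is pure of the same weight.

\subsection{Relative hard Lefschetz}

It remains to use the classical relation between hard Lefschetz and purity at the vertex of a cone.

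\begin{thm}\label{thm:RHL}
Let $f\colon X\to Y$ be projective, let $\eta$ be the first Chern class of an $f$-ample line bundle, and let $S$ be a pure perverse object on $X$. Then
\[\eta^r\colon\pH^{-r}(f_*S)(-r)\to\pH^r(f_*S)\]
is an isomorphism for every $r\geqslant1$.
\end{thm}
\begin{proof}
The question is local on $Y$, and we may replace $\eta$ by a multiple. So assume that $X\subset\PP^N_Y$ and $\eta=c_1(\mathcal O(1))$. Let $p\colon E\to X$ be the total space of $\mathcal O(-1)^{\oplus r}$. The natural map $g\colon E\to Y\times\A^{r(N+1)}$ is proper. Let $i$ be the inclusion of $Y\times0$, and $j$ that of its complement. The inverse image of $Y\times0$ is the zero section of $E$, and $g$ is a closed immersion over the complement.

Let $w$ be the weight of $S$, and put $R=g_*p^*S[r]$. Then $j^*R$ is perverse and pure of weight $w+r$. By base change, $i^!R\to i^*R$ is multiplication by the Euler class of $E$:
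\[(-\eta)^r\colon f_*S(-r)[-r]\to f_*S[r].\]
Its cone is $\Lambda=i^*j_*j^*R$, so we have an exact sequence
\[\pH^{-1}(\Lambda)\to\pH^{-r}(f_*S)(-r)\xrightarrow{\ \pm\eta^r\ }\pH^r(f_*S)\to\pH^0(\Lambda).\]
The two middle terms are pure of weight $w+r$.

The intermediate extension $I=j_{!*}j^*R$ is pure of weight $w+r$, and $\Lambda$ is also the cone of $i^!I\to i^*I$. Therefore $\pH^{-1}(\Lambda)=\pH^{-1}(i^*I)$ has weights $\leqslant w+r-1$, and $\pH^0(\Lambda)=\pH^1(i^!I)$ has weights $\geqslant w+r+1$. So the two outer maps vanish.
\end{proof}

\section{Applications to existing constructions}\label{sec:comparison}

\subsection{Motivic Hodge modules}

For the two theories of Example~\ref{ex:hodge}, the categories $\D(X)$ are Drew's categories of enriched motivic Hodge modules and of motivic Hodge modules. They are denoted by $\mathbf{DH}(X)$ and $\mathrm{DH}(X)$ in \cite[\S 2]{Tub}. The Betti realisation commutes with stalks and with duality, so we obtain the following.

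\begin{cor}
The constructible objects of $\mathrm{DH}(X)$ and of $\mathbf{DH}(X)$ carry a t-structure for which the Betti realisation is perverse t-exact. They satisfy Theorems~\ref{thm:perverse}, \ref{thm:decomposition} and \ref{thm:RHL}.
\end{cor}

The proof has used Hodge theory only over a point, which answers the question of \cite{Tub}. Moreover, Theorem~\ref{thm:perverse} describes the t-structure over any affine variety in terms of affine pairs and constant coefficients. By Tubach's embedding theorem, it agrees with the one induced by Saito's.

\subsection{The motivic t-structure}

Let $F$ be any field, and let $\ell$ be a prime invertible in $F$. Following \cite{Bei2}, a t-structure on $\DM_c(F)$ is \emph{motivic} if it is non-degenerate and if the tensor product and the $\ell$-adic realisation are t-exact. In characteristic zero the next result is due to Beilinson. For abelian varieties, Ancona \cite{Anc} reaches the same conclusion from a conservativity hypothesis.

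\begin{thm}\label{thm:D}
Assume that $\DM_c(F)$ has a motivic t-structure. Then $\ell$-adic homological equivalence and numerical equivalence coincide on every smooth projective variety over $F$.
\end{thm}
\begin{proof}
In any characteristic, the heart is Tannakian, and the motive $M(X)$ of a smooth projective variety is the sum of its shifted cohomology objects \cite[1.3 and 1.4]{Bei2}.

Let $z$ be a cycle of codimension $n$ on $X$ with nonzero cohomology class. We view it as a map $M(X)(-n)[-2n]\to\un$. Its restriction $a\colon M\to\un$ to the summand of degree $0$ is nonzero, so it is an epimorphism in the heart. Let $N$ be its kernel, and let $c\colon\un\to N[1]$ be the connecting map.

The map $c^{\otimes m}$ is invariant under the symmetric group, so it factors through $\mathrm{Sym}^m(N[1])=(\Lambda^mN)[m]$. This object is zero for $m$ large. The object $M$ is a Chow motive. So Lemma~\ref{lem:split} applies to the Chow weight structure and to $\gamma=\Hom(\un,-)$, and gives $c=0$. Hence $a$ has a section. This section is a cycle of dimension $n$ on $X$, with rational coefficients, whose intersection number with $z$ is $1$.
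\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Anc} G. Ancona, \emph{Conservativity of realizations on motives of abelian type over finite fields}, arXiv:1702.04248.
\bibitem{Aok} K. Aoki, \emph{The weight complex functor is symmetric monoidal}, Adv. Math. 368 (2020).
\bibitem{Ayo1} J. Ayoub, \emph{Anabelian presentation of the motivic Galois group in characteristic zero}, preprint.
\bibitem{Ayo2} J. Ayoub, \emph{Weil cohomology theories and their motivic Hopf algebroids}, preprint.
\bibitem{BVK} L. Barbieri-Viale and B. Kahn, \emph{Universal Weil cohomology}, arXiv:2401.14127.
\bibitem{Bei1} A. Beilinson, \emph{On the derived category of perverse sheaves}, Lecture Notes in Math. 1289 (1987).
\bibitem{Bei2} A. Beilinson, \emph{Remarks on Grothendieck's standard conjectures}, arXiv:1006.1116.
\bibitem{BBD} A. Beilinson, J. Bernstein, P. Deligne and O. Gabber, \emph{Faisceaux pervers}, Ast\'erisque 100.
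\bibitem{Bon1} M. Bondarko, \emph{Weight structures vs.\ t-structures; weight filtrations, spectral sequences, and complexes (for motives and in general)}, J. K-Theory 6 (2010).
\bibitem{Bon2} M. Bondarko, \emph{Mixed motivic sheaves (and weights for them) exist if `ordinary' mixed motives do}, Compos. Math. 151 (2015), arXiv:1105.0420.
\bibitem{dCM} M. de Cataldo and L. Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).
\bibitem{CD2} D.-C. Cisinski and F. D\'eglise, \emph{Mixed Weil cohomologies}, Adv. Math. 230 (2012).
\bibitem{CD} D.-C. Cisinski and F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.
\bibitem{Cyc} \emph{Cyclic covers, perverse sheaves and the decomposition theorem}, preprint, arXiv:2612.50960.
\bibitem{WeilI} P. Deligne, \emph{La conjecture de Weil I}, Publ. Math. IH\'ES 43 (1974).
\bibitem{WeilII} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
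\bibitem{Dre} B. Drew, \emph{Motivic Hodge modules}, preprint, 2018.
\bibitem{Elk} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ec. Norm. Sup\'er. 6 (1973).
\bibitem{GR} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800 (2003).
\bibitem{Heb} D. H\'ebert, \emph{Structure de poids \`a la Bondarko sur les motifs de Beilinson}, Compos. Math. 147 (2011).
\bibitem{JY} F. Jin and E. Yang, \emph{K\"unneth formulas for motives and additivity of traces}, Adv. Math. 376 (2021).
\bibitem{KM} N. Katz and W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).
\bibitem{Kle} S. Kleiman, \emph{The standard conjectures}, in \emph{Motives}, Proc. Sympos. Pure Math. 55 (1994).
\bibitem{LC} J. Le and X.-W. Chen, \emph{Karoubianness of a triangulated category}, J. Algebra 310 (2007).
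\bibitem{Nor} M. Nori, \emph{Constructible sheaves}, in \emph{Algebra, arithmetic and geometry (Mumbai, 2000)}, Tata Inst. Fund. Res., 2002.
\bibitem{Sai} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988).
\bibitem{Tub} S. Tubach, \emph{Mixed Hodge modules on stacks}, arXiv preprint, July 2024.
\bibitem{Wil} J. Wildeshaus, \emph{Weights and conservativity}, arXiv:1509.03532.
\end{thebibliography}

\end{document}
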